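\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\RN}{\mathbb R^n}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\dg}{\,d\gamma}

\begin{document}

\title{\bf Uniqueness of bound states to the logarithmic Schr\"odinger equation without radial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider all nontrivial real solutions, radial or not, of
\[
\Delta u+u\log u^2=0,\qquad u\in H^1(\RN),\qquad n\ge2 .
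\]
We prove that each of them satisfies $\log|u(r\omega)|=-r^2/2+h_u(\omega)r+O(1)$ as $r\to\infty$, for all directions $\omega$ outside a closed set of Hausdorff dimension at most $n-2$. The values of $h_u$ on any set of directions of dimension greater than $n-2$ determine $u$ up to sign, and this threshold is optimal. If $h_u$ equals a constant $\rho$ on such a set, then $u$ is radial, $\rho$ is a term $\rho_k$ of a sequence $0=\rho_0<\rho_1<\cdots$, and $u$ has exactly $k$ nodes. This contains the theorem of Liu, Sun and Zou on the uniqueness of the radial solution with $k$ nodes, and it replaces their decay estimate by an exact expansion. The proof uses an entropy monotonicity formula for an associated heat flow in place of the shooting method.
\end{abstract}

\section{Introduction}

This paper is about the uniqueness of real-valued solutions of
\begin{equation}\label{eq}
\Delta u+u\log u^2=0,\qquad u\in H^1(\RN),\qquad n\ge2 .
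\end{equation}
We call every nontrivial distributional solution of \eqref{eq} a \emph{bound state}. No symmetry or sign condition is part of this definition. The basic example is the Gausson
\[
u_0(x)=\exp\Big(\frac n2-\frac{|x|^2}{2}\Big).
\]
Equation \eqref{eq} governs the standing waves in the nonlinear wave mechanics of Bialynicki-Birula and Mycielski \cite{BM}, where the logarithm is chosen so that a product of solutions in separate variables is again a solution.

Up to translation, $u_0$ is the only positive solution; see d'Avenia, Montefusco and Squassina \cite{DMS} and Troy \cite{Troy}. Shuai \cite{Shuai} proved that for every $n\ge2$ and $k\ge1$ there is a radial bound state with exactly $k$ zeros in $r=|x|>0$. Troy asked whether it is unique, which is the logarithmic case of a conjecture of Berestycki and Lions \cite{BL}. For $n=2$ the answer follows from the work of Cort\'azar, Garc\'ia-Huidobro and Yarur \cite{CGY}. Tang \cite{Tang} proved the conjecture for the power nonlinearity when $n\ge3$, and Liu, Sun and Zou adapted his method to obtain the following result.

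\medskip
\noindent\textbf{The theorem of Liu, Sun and Zou \cite{LSZ}.} \emph{For $n\ge2$ and $k\ge1$, exactly one radial bound state $u_k$ has $k$ zeros and $u_k(0)>0$. As $r\to\infty$, it satisfies}
\begin{equation}\label{olddecay}
\frac{u_k'(r)}{ru_k(r)}\to-1,\qquad u_k(r)=O\big(e^{-(\frac12-\epsilon)r^2}\big)\quad\text{for every }\epsilon>0 .
\end{equation}

Tang's method has also been carried over to sublinear equations by Zhang and Zhang \cite{ZZ} and to general classes of nonlinearities by Yang and Zhou \cite{YZ}. Chen and Wang \cite{CW} proved uniqueness and radial nondegeneracy of the radial nodal solutions of the logarithmic equation in balls.

All these results on sign-changing solutions assume radial symmetry. Without it, the number of nodal domains does not determine the solution. Indeed, if $n\ge3$ and $\bar u_k$ is the planar radial bound state with $k\ge1$ zeros, then
\begin{equation}\label{product}
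\bar u_k(x_1,x_2)\prod_{i=3}^n e^{(1-x_i^2)/2}
\end{equation}
is a bound state with $k+1$ nodal domains that is not radial about any point. A uniqueness theorem for all bound states therefore needs a different invariant. Our main result says that the exponential correction to the Gaussian decay is such an invariant, even when it is observed only on a thin set of rays. Throughout, $\dim$ denotes Hausdorff dimension.

\begin{theorem}\label{T1}
Let $n\ge2$, let $u$ and $v$ be bound states, and let $E\subset\Sph$ satisfy $\dim E>n-2$. If
\[
|u(r\omega)|=e^{o(r)}|v(r\omega)|\quad\text{as }r\to\infty,\qquad\text{for each }\omega\in E,
\]
then $u=v$ or $u=-v$.
\end{theorem}

Any set $E$ of positive surface measure is admissible, and no uniformity in $\omega$ is required. The next theorem contains the theorem of Liu, Sun and Zou and characterizes the states $u_k$ among all bound states.

\begin{theorem}\label{T2}
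Let $n\ge2$. There are numbers $0=\rho_0<\rho_1<\rho_2<\cdots$, with $\rho_k\to\infty$, for which the following hold.
\begin{itemize}
\item[(i)] For each $k\ge0$, exactly one radial bound state $u_k$ has $k$ zeros and $u_k(0)>0$. As $r\to\infty$,
\begin{equation}\label{radexp}
|u_k(r)|=\exp\Big(\frac n2-\frac{(r-\rho_k)^2}{2}-\frac{(n-1)\rho_k}{4r}+O(r^{-2})\Big),\quad
\frac{u_k'(r)}{u_k(r)}=-r+\rho_k+O(r^{-2}).
\end{equation}
\item[(ii)] Let $u$ be any bound state, and let $\rho\in\R$, $a\in\RN$. Suppose that
\begin{equation}\label{iso}
\log|u(r\omega)|=-\frac{r^2}2+(\rho+a\cdot\omega)r+o(r)\quad\text{as }r\to\infty
\end{equation}
for each $\omega$ in a set $E\subset\Sph$ with $\dim E>n-2$. Then $\rho=\rho_k$ and $u=\pm u_k(\cdot-a)$ for some $k\ge 0$.
\end{itemize}
\end{theorem}

In particular, one cannot take $\epsilon=0$ in \eqref{olddecay} for any $k\ge1$. Both theorems rest on the following description of an arbitrary bound state near infinity.

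\begin{theorem}\label{T3}
Let $n\ge2$ and let $u$ be a bound state.
\begin{itemize}
\item[(i)] The limit
\begin{equation}\label{defh}
h_u(x)=\lim_{s\to\infty}\frac1{2s}\Big(\log\int_{\RN}u^2(z)e^{2sx\cdot z}\,dz-s^2|x|^2\Big)
\end{equation}
exists, is continuous and is positively homogeneous of degree one. Moreover, $|u(x)|\le Ce^{-|x|^2/2+h_u(x)}$ on $\RN$.
\item[(ii)] There is a closed set $\Sigma_u\subset\Sph$ with $\dim\Sigma_u\le n-2$ such that $h_u$ is smooth near every $\omega\in\Sph\setminus\Sigma_u$ and, locally uniformly in such $\omega$,
\[
|u(r\omega)|=u_0\big(r\omega-\nabla h_u(\omega)\big)\big(1+O(r^{-1})\big)\quad\text{as }r\to\infty .
\]
\item[(iii)] If $v$ is a bound state and $h_u-h_v$ vanishes to infinite order at one point of $\Sph\setminus(\Sigma_u\cup\Sigma_v)$, then $u=\pm v$.
\end{itemize}
\end{theorem}

\begin{remark}\rm
The condition $\dim E>n-2$ cannot be weakened to $\dim E\ge n-2$. The quotient $u_0(r\omega-a)/u_0(r\omega)$ is constant for $\omega\perp a$, so Theorem \ref{T1} fails on a great sphere. The nonradial solution \eqref{product} satisfies \eqref{iso}, with $a=0$, on the $(n-2)$-dimensional set $\{\omega_1^2+\omega_2^2=1/2\}$.
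\end{remark}

We call $h_u$ the \emph{indicator} of $u$. It plays the role of the far-field pattern in Rellich's theorem \cite{Rellich}, and of the asymptotic cone in L.~Wang's uniqueness theorem for self-shrinkers \cite{Wang}.

The proof starts from the observation that translating $u/u_0$ to infinity along a ray, with time $t=\log r$, produces a solution of the heat equation $2W_t=\Delta W+W\log W^2$. The deficit in the logarithmic Sobolev inequality decreases along this flow. This monotonicity is modeled on the formulas of Giga and Kohn \cite{GK} and of Poon \cite{Poon}. It yields the indicator, and a dimension reduction in the spirit of \cite{Simon} shows that the flow approaches a Gausson in most directions. Uniqueness then becomes a question of backward uniqueness from $t=\infty$, which we treat by the classical method of Dirichlet quotients \cite{BT}. The main difficulty is that the potential $\log u^2$ is singular on a nodal set that may be unbounded. We control it by applying the monotonicity formula at all small scales, together with a stopping-time argument of John--Nirenberg type \cite{JN}.

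To order the numbers $\rho_k$, we compare two radial solutions by transporting mass between their nodal intervals. For earlier uses of transport and of mass variables in uniqueness problems, see \cite{CNV,DYY}. We do not use the uniqueness results of \cite{CGY,LSZ,Tang}; the existence of $u_k$ is taken from \cite{Shuai}. The nondecaying radial solutions, which are also classified in \cite{LSZ}, are not considered here.

Section \ref{S2} constructs the indicator and establishes the asymptotic behavior. Section \ref{S3} contains the uniqueness arguments and the proofs of the three theorems.

\section{Preliminaries}\label{S2}

We write
\[
f(s)=s\log s^2,\qquad \ell(x)=\log(e+|x|),\qquad d\gamma=\pi^{-n/2}e^{-|y|^2}dy,\qquad \cL=\Delta-2y\cdot\nabla,
\]
and $\|\cdot\|$ is the norm of $L^2(\RN)$. Constants may depend on $n$ and on the bound states under consideration. The logarithmic Sobolev inequality \cite{Gross}, combined with Jensen's inequality, states that
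\begin{equation}\label{LSI}
0\le\int g^2\log g^2\dg\le\int|\nabla g|^2\dg\qquad\text{if }g\in H^1(\gamma),\quad \int g^2\dg=1 .
\end{equation}
Equality on the right holds only if $g=ce^{a\cdot y}$; see \cite{Carlen}. We also use the Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
\|w\|_{L^{2n/(n-1)}}^2\le C\|w\|_{L^2}\|w\|_{H^1}
\end{equation}
on $\RN$ and on unit cubes. A direct calculation gives
\begin{equation}\label{conj}
\Delta(u_0\Phi)+f(u_0\Phi)=u_0\big(\cL\Phi+f(\Phi)\big).
\end{equation}
Thus, for a bound state $u$, the quotient $\phi=\phi_u=u/u_0$ solves
\begin{equation}\label{eqphi}
\cL\phi+f(\phi)=0 .
\end{equation}

\subsection{Some basic properties}

\begin{lemma}\label{Lreg}
\begin{itemize}
\item[(i)] Let $W\in L^\infty(\R;L^2(\RN))$ solve
\begin{equation}\label{heat}
2W_t=\Delta W+f(W).
\end{equation}
Then $W$, $\nabla W$, $D^2W$ and $W_t$ are bounded and uniformly H\"older continuous, with bounds depending only on $n$ and $\sup_t\|W(t)\|$.
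\item[(ii)] Every nonzero solution $u\in L^2(\RN)$ of $\Delta u+f(u)=0$ is a bound state. It satisfies $\max|u|\ge1$ and
\begin{equation}\label{growth}
|\phi(x)|+|\nabla\phi(x)|+\|D^2\phi\|_{L^2(B_1(x))}\le Ce^{C|x|}.
\end{equation}
\item[(iii)] If $u$ is a bound state with $\phi=ce^{a\cdot y}$, then $u=\pm u_0(\cdot-a)$. Every bound state with $\|u\|\le\|u_0\|$ has this form.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $|f(s)|\le C(1+|s|^{1+1/(n+2)})$. Suppose that $W$ is bounded in $L^q$, $q\ge2$, on all unit cylinders. The interior $L^p$ estimates for the heat equation and the parabolic Sobolev embedding then lower $1/q$ by $1/(n+2)$, or give an $L^\infty$ bound. After finitely many steps $W$ is bounded, and hence uniformly H\"older continuous. Since $f$ is locally H\"older continuous, the Schauder estimates apply.

(ii) By (i), $u\in C^2$ and $u\to0$ at infinity. At a maximum point of $|u|$ we have $u^2\log u^2=-u\Delta u\ge0$, so $\max|u|\ge1$. The function $b(s)=e^{(1-s^2)/2}$ solves $b''+f(b)=0$, with $b(\sqrt3)=1/e$, and $f$ is strictly decreasing on $[-1/e,1/e]$. Choose $R>0$ so that $|u|\le1/e$ for $|x|\ge R+\sqrt3$. For $\omega\in\Sph$, the function $\pm u-b(x\cdot\omega-R)$ is strictly subharmonic wherever it is positive in the half-space $x\cdot\omega>R+\sqrt3$. By the maximum principle it is nonpositive there. Hence $|u|+|f(u)|\le Ce^{-|x|^2/2+C|x|}$, and the interior $W^{2,p}$ estimates give \eqref{growth}.

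(iii) Substituting $ce^{a\cdot y}$ in \eqref{eqphi} gives $\log c^2=-|a|^2$, which proves the first claim. Testing \eqref{eqphi} with $\phi$ shows that $g=\phi/\|\phi\|_{L^2(\gamma)}$ satisfies
\begin{equation}\label{nehari}
\int\big(|\nabla g|^2-g^2\log g^2\big)\dg=\log\int\phi^2\dg=\log\frac{\|u\|^2}{\|u_0\|^2}.
\end{equation}
If $\|u\|\le\|u_0\|$, then $g$ is an extremal of \eqref{LSI}.
\end{proof}

For the rest of this section we fix a bound state $u$. For $x\in\RN$ and $\sigma>0$, let
\[
\Phi(y)=\phi(x+\sqrt\sigma\,y),\qquad M(x,\sigma)=\int\Phi^2\dg,\qquad g=M^{-1/2}\Phi,
\]
\[
I(x,\sigma)=\int|\nabla g|^2\dg,\qquad S(x,\sigma)=\int g^2\log g^2\dg,\qquad N=I-\sigma S .
\]
The bound \eqref{growth} justifies all differentiations of these integrals and all integrations by parts below.

\begin{lemma}\label{Lmono}
Along the curves $dx/dt=x$, $d\sigma/dt=2(\sigma-1)$ we have
\begin{equation}\label{mono}
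\frac{d}{dt}\log M=\log M-\frac N\sigma,\qquad
\frac{dN}{dt}=-4\sigma\int g_t^2\dg+2(1-\sigma)S .
\end{equation}
\end{lemma}

\begin{proof}
By the chain rule and \eqref{eqphi},
\begin{equation}\label{eqPhi}
2\Phi_t=\sigma^{-1}\cL\Phi+f(\Phi).
\end{equation}
Testing with $\Phi$ gives the first identity. It follows that $2g_t=\sigma^{-1}\cL g+f(g)+\sigma^{-1}Ng$. Since $\int gg_t\dg=0$,
\[
\frac{dI}{dt}-\sigma\frac{dS}{dt}=-2\int\big(\cL g+\sigma f(g)\big)g_t\dg=-4\sigma\int g_t^2\dg ,
\]
which gives the second identity.
\end{proof}

\subsection{The indicator and the associated heat flow}

We first use Lemma \ref{Lmono} with $\sigma\equiv1$. Put
\[
G(x)=\tfrac12\log M(x,1),\qquad D(x)=N(x,1).
\]
By \eqref{LSI} and \eqref{mono}, the continuous function $D$ is nonnegative and nonincreasing along rays. Thus $0\le D\le D(0)$, and we may define
\[
D_\infty(x)=\lim_{s\to\infty}D(sx),\qquad \delta(x)=D(x)-D_\infty(x).
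\]
Note that $\delta(sx)$ decreases to $0$ as $s\to\infty$, and that
\begin{equation}\label{laplace}
e^{2G(x)+|x|^2}=\|u_0\|^{-2}\int u^2(z)e^{2x\cdot z}\,dz .
\end{equation}

\begin{lemma}\label{Lh}
The limit $h=h_u$ in \eqref{defh} exists, is continuous and is positively homogeneous of degree one. For all $x,y\in\RN$,
\begin{gather}
\tfrac12D_\infty(x)\le G(x)-h(x)\le\tfrac12D(x),\label{Gh}\\
|h(x+y)-h(x)|\le C(1+|y|)\,\ell(x).\label{loglip}
\end{gather}
\end{lemma}

\begin{proof}
The first identity in \eqref{mono} reads $\frac d{ds}\big(G(sx)/s\big)=-D(sx)/(2s^2)$. Hence
\[
h(x)=\lim_{s\to\infty}\frac{G(sx)}s=G(x)-\frac12\int_1^\infty\frac{D(sx)}{s^2}\,ds .
\]
This proves everything except \eqref{loglip}. By \eqref{laplace}, $G+|x|^2/2$ is convex, so \eqref{Gh} gives $h(x+y)+h(x-y)-2h(x)\ge-|y|^2-D(0)$. Applying this to $x/|y|$ and $y/|y|$, we obtain
\begin{equation}\label{zyg}
h(x+y)+h(x-y)-2h(x)\ge-C|y| .
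\end{equation}
Let $a_j=2^{-j}\big(h(x+2^jy)-h(x)\big)$. Then $a_j\le a_{j+1}+C|y|$ by \eqref{zyg}, and $a_j\le C(2^{-j}|x|+|y|)$. Choosing $2^j$ comparable to $e+|x|$ gives $a_0\le C(1+|y|)\ell(x)$. The lower bound follows from this bound for $-y$ and from \eqref{zyg}.
\end{proof}

The central objects of the proof are the functions
\begin{equation}\label{defW}
W_x(y)=e^{-h(x)}u_0(y)\,\phi(x+y),\qquad x\in\RN .
\end{equation}
It is immediate from the definition that
\begin{equation}\label{normW}
\|W_x\|=e^{G(x)-h(x)}\|u_0\|
\end{equation}
and that, for $\eta,q\in\RN$,
\begin{equation}\label{tilt}
W_{x+\eta}(y+q)=\Lambda\, e^{\eta\cdot y+|\eta|^2/2}\,W_x(y+\eta+q),\qquad \Lambda=e^{\eta\cdot q+h(x)-h(x+\eta)} .
\end{equation}

\begin{lemma}\label{LW}
\begin{itemize}
\item[(i)] For each $x$, the function $t\mapsto W_{e^tx}$ solves \eqref{heat}. The family $\{W_x\}$ is bounded in $C^{2,\alpha}(\RN)$ for some $\alpha>0$, and
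\begin{equation}\label{upper}
|\phi(x)|\le Ce^{h(x)},\qquad |W_x(y)|\le Ce^{-|y|^2/2+C(1+|y|)\ell(x)} .
\end{equation}
In particular, $x\mapsto W_x$ is continuous from $\RN$ to $L^\infty(\RN)$.
\item[(ii)] For $0<\kappa<1$ we have $\int_{\{|W_x|\le\kappa\}}W_x^2\,dy\le C/|\log\kappa|$. In particular, $\inf_x\max|W_x|>0$.
\item[(iii)] If $\delta(x_j)\to0$ and $q_j\in\RN$, then a subsequence of $W_{x_j}(\cdot+q_j)$ converges in $C^2_{\rm loc}$ to zero or to a bound state.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The equation follows from \eqref{eqPhi}, \eqref{conj} and $\frac d{dt}h(e^tx)=h(e^tx)$. By \eqref{Gh} and \eqref{normW}, $\|u_0\|\le\|W_x\|\le C$, so Lemma \ref{Lreg}(i) applies uniformly in $x$. The bound on $W_x(0)$ is the first inequality in \eqref{upper}, and the second follows from it by \eqref{loglip}.

(ii) Along a ray we have $W=e^{G-h}u_0g$ and
\begin{equation}\label{Ghdot}
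\Big|\frac d{dt}(G-h)\Big|=\big|G-h-\tfrac12D\big|\le\tfrac12\delta .
\end{equation}
Testing \eqref{heat} with $W$ therefore gives $\int W^2\log W^2\ge\frac d{dt}\|W\|^2\ge-C$. Since $W$ is bounded in $L^2\cap L^\infty$, we get $\int W^2|\log W^2|\le C$, which proves (ii).

(iii) By \eqref{mono} and \eqref{Ghdot}, $\int_0^1\|\partial_tW_{e^tx}\|^2dt\le C\delta(x)$. The time derivatives are uniformly H\"older continuous, so $\Delta W_{x_j}+f(W_{x_j})\to0$ uniformly. The conclusion follows from (i) and Lemma \ref{Lreg}(ii).
\end{proof}

\subsection{The asymptotic behavior at infinity}

Where $\phi\ne0$, the function $\psi=\log|\phi|$ is smooth and solves
\begin{equation}\label{eqpsi}
\Delta\psi+|\nabla\psi|^2-2x\cdot\nabla\psi+2\psi=0 .
\end{equation}
Equivalently, $\Psi(\tau,X)=\tau\psi(X/\tau)$ solves
\begin{equation}\label{eqPsi}
2\Psi_\tau=-\tau\Delta_X\Psi-|\nabla_X\Psi|^2 .
\end{equation}
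We call $\omega\in\Sph$ a \emph{regular direction} of $u$ if, for some $\tau_0>0$, the function $\Psi$ is finite on $(0,\tau_0)\times B_{\tau_0}(\omega)$ and extends to a $C^\infty$ function on $[0,\tau_0)\times B_{\tau_0}(\omega)$ with $\Psi(0,\cdot)=h$. The remaining directions form a closed set $\Sigma_u$.

By a \emph{cone about $\omega$} we mean a set $\{x:|x|>R,\ |x/|x|-\omega|<\theta\}$ with $0<\theta<1$. A \emph{smaller} cone has a smaller $\theta$ and a larger $R$.

\begin{proposition}\label{Preg}
There is $\epsilon_*>0$ such that every $\omega\in\Sph$ with $D_\infty(\omega)<\epsilon_*$ is regular.
\end{proposition}

\begin{proof}
\emph{Step 1. Choice of $\epsilon_*$.} Suppose that $D(x_j)\to0$, and let $q_j$ be a maximum point of $|W_{x_j}|$. By Lemma \ref{LW}, a subsequence of $W_{x_j}(\cdot+q_j)$ converges locally to a bound state. By \eqref{Gh} and \eqref{normW}, $\|W_{x_j}\|\to\|u_0\|$. Lemma \ref{Lreg}(iii) shows that the limit is $\pm u_0$. The convergence is then strong in $L^2$, and by interpolation it holds in $C^2(\RN)$.

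Thus, when $D(\xi)$ is small, $W_\xi$ is close in $C^2(\RN)$ to a translate of $\pm u_0$. The only critical point of $u_0$ is the origin, where $u_0>1$, and $D^2\log u_0=-\mathrm{Id}$. We can therefore fix $\epsilon_*>0$ with the following property. If $D(\xi)<\epsilon_*$, then $\max|W_\xi|>1$, and every critical point $y$ of $W_\xi$ with $|W_\xi(y)|\ge1$ satisfies
\begin{equation}\label{crit}
|W_\xi(y)|>1,\qquad \big|D^2\log|W_\xi|(y)+\mathrm{Id}\big|\le\tfrac14 .
\end{equation}
Here and below, tensors carry the Euclidean norm.

\emph{Step 2. If $D_\infty(\omega)<\epsilon_*$, then on some cone $\Gamma$ about $\omega$ we have}
\begin{equation}\label{cone}
\phi\ne0,\qquad|\psi-h|\le C\ell^2,\qquad|\nabla\psi|\le C\ell,\qquad|D^2\psi|\le\tfrac14 .
\end{equation}
By continuity and monotonicity, $D<\epsilon_*$ on a cone $\Gamma_0$ about $\omega$. Call $x$ a \emph{peak} if there is $y$ such that $y$ is a critical point of $W_{x-y}$ and $|W_{x-y}(y)|\ge1$. By \eqref{defW}, this forces $\phi(x)\ne0$ and $y=\nabla\psi(x)$. Moreover,
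\begin{equation}\label{peak}
1\le e^{-h(x-y)}u_0(y)|\phi(x)|\le Ce^{h(x)-h(x-y)-|y|^2/2},
\end{equation}
so $|y|\le C_0\ell(x)$ by \eqref{loglip}. In particular, the set of peaks is closed.

Choose a cone $\Gamma$ about $\omega$ such that $x-y\in\Gamma_0$ whenever $x\in\Gamma$ and $|y|\le C_0\ell(x)$. At a peak $x\in\Gamma$, the inequalities \eqref{crit} hold with $\xi=x-y$. By the first of them, all points $x'$ near $x$ are peaks, with $y'=\nabla\psi(x')$. If $s$ is large and $y$ is a maximum point of $|W_{s\omega}|$, then $s\omega+y$ is a peak, and it lies in $\Gamma$ by \eqref{upper}. Since $\Gamma$ is connected, all its points are peaks. Now \eqref{cone} follows from \eqref{crit}, \eqref{peak} and \eqref{loglip}.

\emph{Step 3. A comparison principle.} Let $\cA=\Delta+2(\nabla\psi-x)\cdot\nabla$. Suppose that, on a cone contained in $\Gamma$, a function $w$ satisfies
\begin{equation}\label{sub}
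0\le w\le C|x|^K,\qquad \cA w\ge2\lambda w-C|x|^{-\mu},
\end{equation}
where $K>0$ and $\lambda>\mu>0$. We claim that $w=O(|x|^{-\mu})$ on every smaller cone.

Let $\chi$ be a smooth function of $x/|x|$ with values in $[0,1]$, equal to $0$ on the smaller cone and to $1$ near the lateral boundary of the larger one. Fix an integer $J>4(K+\mu)+2$. We have $(\cA-2\lambda)|x|^\beta=(-2\beta-2\lambda+o(1))|x|^\beta$ for every $\beta$. By \eqref{cone} and Young's inequality,
\[
(\cA-2\lambda)\big(|x|^K\chi^J\big)\le|x|^K\big(-2K\chi^J+C|x|^{-1/2}\chi^{J-2}\big)\le C|x|^{K-J/4}=o(|x|^{-\mu}).
\]
Hence $B=|x|^{-\mu}+|x|^K\chi^J+\epsilon|x|^{K+1}$ satisfies $(\cA-2\lambda)B\le-(\lambda-\mu)|x|^{-\mu}$ for $|x|\ge R$, with $R$ independent of $\epsilon>0$. The maximum principle gives $w\le CB$ with $C$ independent of $\epsilon$. Letting $\epsilon\to0$ proves the claim.

\emph{Step 4. On every cone smaller than $\Gamma$,}
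\begin{equation}\label{symbol}
|D^m\psi|\le C_m|x|^{5/4-m},\qquad m\ge1 .
\end{equation}
Differentiating \eqref{eqpsi}, we find for $|\beta|=m\ge1$ that
\begin{equation}\label{diff}
\cA\,\partial^\beta\psi=2(m-1)\partial^\beta\psi-\sum_{0<\alpha<\beta}\binom\beta\alpha\nabla\partial^\alpha\psi\cdot\nabla\partial^{\beta-\alpha}\psi .
\end{equation}
By \eqref{cone} and Schauder estimates on balls of radius $1/|x|$, every derivative of $\psi$ grows at most polynomially on smaller cones. Let $w_m=|D^m\psi|^2$. For $m=2$, \eqref{diff} reads $\cA D^2\psi=2D^2\psi-2(D^2\psi)^2$. Hence $\cA w_2\ge3w_2$ by \eqref{cone}, and $D^2\psi\to0$ by Step 3.

The case $m=1$ of \eqref{symbol} is contained in \eqref{cone}. Let $m\ge2$, and assume \eqref{symbol} for all lower orders. Then \eqref{diff} gives, for large $|x|$,
\[
\cA w_m\ge\big(4m-4-C|D^2\psi|\big)w_m-C|x|^{1/2-m}w_m^{1/2}\ge\big(4m-\tfrac92\big)w_m-C|x|^{1-2m}.
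\]
Step 3, with $\lambda=2m-\frac94$ and $\mu=2m-\frac52$, proves \eqref{symbol}.

Finally, \eqref{symbol} says that $D_X^m\Psi=O(\tau^{-1/4})$ for $m\ge1$ and $X$ near $\omega$. By \eqref{eqPsi}, $\partial_\tau D^m_X\Psi=O(\tau^{-1/2})$ for $m\ge0$. Thus all $X$-derivatives of $\Psi$ extend continuously to $\tau=0$, and by \eqref{eqPsi} so do all mixed derivatives. The bound on $\psi-h$ in \eqref{cone} gives $\Psi(0,\cdot)=h$.
\end{proof}

\begin{proposition}\label{Pdim}
We have $\dim\Sigma_u\le n-2$.
\end{proposition}

\begin{proof}
The set $\cS=\{x\ne0:D_\infty(x)\ge\epsilon_*\}$ contains $s\Sigma_u$ for every $s>0$. Since $\dim(A\times\R)\ge\dim A+1$ for nonempty closed sets $A$, it suffices to show that $\dim\cS\le n-1$. We pass to subsequences freely.

\emph{Step 1. There is $\epsilon_1\in(0,1)$ such that $\|W_x-W_{x'}\|_\infty\ne\frac12$ whenever $\delta(x)$, $\delta(x')$ and $|x-x'|$ are at most $\epsilon_1$.}

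Otherwise there are $x_j,x_j'$ for which these three quantities tend to zero and $|W_{x_j}-W_{x'_j}|$ has maximum $\frac12$, attained at some $q_j$. Let $U$ and $U'$ be the limits of $W_{x_j}(\cdot+q_j)$ and $W_{x_j'}(\cdot+q_j)$ given by Lemma \ref{LW}(iii). Then $\|U-U'\|_\infty=\frac12$. A bound state has supremum norm at least $1$, so neither limit is zero. By \eqref{tilt}, $U'=\Lambda U$ for some $\Lambda>0$. Both functions solve \eqref{eq}, so $\Lambda=1$, which is a contradiction.

\emph{Step 2. For each $\theta\in(0,1)$ there is $\epsilon\in(0,\epsilon_1)$ such that, if $x\in\cS$ and $\delta(x)\le\epsilon$, then the set
\[
Y(x)=\big\{\eta:\ |\eta|\le1,\ \delta(x+\eta)\le\epsilon,\ \|W_{x+\eta}-W_x\|_\infty\le\tfrac12\big\}
\]
lies within distance $\theta\epsilon_1$ of a hyperplane through the origin.}

Suppose that this fails at points $x_j$, for a sequence $\epsilon\to0$. We can then choose $\eta_j^1,\dots,\eta_j^n\in Y(x_j)$, each at distance more than $\theta\epsilon_1$ from the span of its predecessors. Their limits $\eta^1,\dots,\eta^n$ form a basis. Define $p_j\in\RN$ by
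\[
\eta_j^l\cdot p_j=h(x_j+\eta_j^l)-h(x_j),\qquad l=1,\dots,n .
\]
Let $q_j$ be any sequence for which $|W_{x_j}(q_j)|$ stays away from zero. Then $W_{x_j}(\cdot+q_j)$ converges to a bound state $U$. The limit $U^l$ of $W_{x_j+\eta^l_j}(\cdot+q_j)$ is also a bound state, because $\|U^l-U\|_\infty\le\frac12$. By \eqref{tilt}, the numbers $\eta_j^l\cdot(q_j-p_j)$ have finite limits. Thus $p_j-q_j$ converges to some $a\in\RN$, and
\[
\phi_{U^l}(y)=e^{-\eta^l\cdot a}\phi_U(y+\eta^l).
\]
Both $\phi_{U^l}$ and $\phi_U$ solve \eqref{eqphi}. Subtracting the two equations gives $\eta^l\cdot\nabla\phi_U=(\eta^l\cdot a)\phi_U$ for each $l$. Hence $\phi_U=ce^{a\cdot y}$ and $U=\pm u_0(\cdot-a)$, that is, $W_{x_j}(\cdot+p_j)\to\pm u_0$ locally.

Such sequences $q_j$ exist by Lemma \ref{LW}(ii). Since the argument applies to each of them, along any subsequence, for every $\kappa>0$ the sets $\{|W_{x_j}|>\kappa\}$ stay within bounded distance of $p_j$. Lemma \ref{LW}(ii) now gives $\|W_{x_j}\|\to\|u_0\|$. By \eqref{normW} and \eqref{Gh}, $D_\infty(x_j)\to0$. This contradicts $x_j\in\cS$.

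\emph{Step 3. Covering.} Fix $\theta$ and the corresponding $\epsilon$. Then $\cS$ is the union of the sets
\[
\cS_i=\{x\in\cS:\ |x|\le i,\ \delta(ix)\le\epsilon\},\qquad i=1,2,\dots
\]
By uniform continuity, there is $r_i\in(0,\epsilon_1/i)$ such that $\|W_{ix}-W_{ix'}\|_\infty<\frac12$ for $x,x'\in\cS_i$ with $|x-x'|\le r_i$. Let $x,x'\in\cS_i$ and $|x-x'|\le r\le r_i$. By Step 1 and continuity in $s$, we have $\|W_{sx}-W_{sx'}\|_\infty<\frac12$ for $i\le s\le\epsilon_1/r$. For $s=\epsilon_1/r$ this gives $s(x'-x)\in Y(sx)$.

By Step 2, $\cS_i\cap B_r(x)$ lies within distance $\theta r$ of a hyperplane. It is therefore covered by $C_n\theta^{1-n}$ balls of radius $\theta r$ centered in $\cS_i$, where $C_n$ depends only on $n$. Iterating, we obtain $\dim\cS_i\le n-1+\log C_n/|\log\theta|$. The same bound holds for $\cS$, and we let $\theta\to0$.
\end{proof}

\section{Proof of the main results}\label{S3}

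\subsection{The analysis of general bound states}

The first result controls the singular potential in every direction, regular or not.

\begin{proposition}\label{Plog}
Let $u$ be a bound state. For every unit cube $Q_0$ with center $x_0$,
\[
\big\|\log\phi^2-2h\big\|_{L^{2n}(Q_0)}\le C\ell(x_0)^{2n+2}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1. We show that $I(x,\sigma)\le C\ell(x)^2$ for $0<\sigma\le\frac14$.} Let $K(x,\sigma)=\log M(x,\sigma)-2h(x)$. By \eqref{upper} and \eqref{loglip}, $K\le C\ell(x)^2$ for $\sigma\le2$. By \eqref{Gh}, $K(x,1)\ge0$. The function $\lambda\mapsto\log\int\phi^2(z)e^{-\lambda|z-x|^2}dz$ is convex. Comparing its values at $\frac12$, at $1$ and at $\lambda\in[2,4]$, we obtain
\begin{equation}\label{Kbound}
|K(x,\sigma)|\le C\ell(x)^2\qquad\text{for }\tfrac14\le\sigma\le\tfrac12 .
\end{equation}
Now let $\sigma\le\frac14$, and consider the curve $(e^tx,\,1-(1-\sigma)e^{2t})$ for $t\le0$. Along it, \eqref{LSI} and \eqref{mono} give
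\[
N\ge(1-\sigma(t))I\ge0,\qquad \frac{dN}{dt}\le2N,\qquad\frac{dK}{dt}=K-\frac N{\sigma(t)} .
\]
We have $\frac14\le\sigma(t)\le\frac12$ on a subinterval of $[-1,0]$ of length $\frac12\log\frac32$. Integrating the last identity over it and using \eqref{Kbound}, we find a time at which $N\le C\ell(x)^2$. The two inequalities then give the claim at $t=0$.

\emph{Step 2. Doubling.} Fix $L=C\ell(x_0)^2$ so that $I+n\le L$ on $Q_0\times(0,\frac14]$. There, the function $w=\pi^{-n/4}e^{-|y|^2/2}g$ satisfies
\begin{equation}\label{osc}
\|w\|=1,\qquad \int\big(|\nabla w|^2+|y|^2w^2\big)dy=I+n\le L .
\end{equation}
Consequently,
\begin{equation}\label{dM}
\sqrt\sigma\,|\nabla_x\log M|=2\Big|\int g\nabla g\dg\Big|\le2\sqrt L,\qquad
|\sigma\partial_\sigma\log M|=\Big|\int g\,y\cdot\nabla g\dg\Big|\le L .
\end{equation}
Let $Q$ be a dyadic subcube of $Q_0$ with center $x_Q$ and side $r$. Put $\sigma_Q=r^2/(16L)$, $M_Q=M(x_Q,\sigma_Q)$ and $m(Q)=|Q|^{-1}\int_Q\phi^2$, and consider the probability measure
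\[
d\mu_Q=M_Q^{-1}\phi^2k_Q\,dz,\qquad k_Q(z)=(\pi\sigma_Q)^{-n/2}e^{-|z-x_Q|^2/\sigma_Q}.
\]
It is the image of $w^2dy$ under $y\mapsto x_Q+\sqrt{\sigma_Q}\,y$. By \eqref{osc} and Chebyshev's inequality, $\mu_Q(Q)\ge\frac34$. Since $e^{-CL}\le|Q|k_Q\le CL^{n/2}$ on $Q$, it follows that
\begin{equation}\label{Mm}
|\log M_Q-\log m(Q)|\le CL .
\end{equation}
Combining this with \eqref{dM} and \eqref{Kbound}, we get
\begin{equation}\label{doubling}
m(Q')\ge e^{-CL}m(Q)\quad\text{for each child $Q'$ of $Q$},\qquad \log m(Q_0)\ge2h(x_0)-CL^2 .
\end{equation}

\emph{Step 3. Stopping cubes.} Given $Q$, select the maximal dyadic subcubes $Q'$ with $m(Q')\le e^{-C_1L}m(Q)$, and let $F$ be their union. If $C_1$ is large, \eqref{Mm} and the upper bound for $k_Q$ give $\mu_Q(F)\le\frac14$. Let $A=(Q\setminus F-x_Q)/\sqrt{\sigma_Q}$. By H\"older's inequality, \eqref{GN} and \eqref{osc},
\[
\tfrac12\le\int_Aw^2\,dy\le C|A|^{1/n}L^{1/2}.
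\]
Thus $|F|\le(1-cL^{-n})|Q|$. By \eqref{doubling} and maximality, each selected cube has $m(Q')\ge e^{-C_2L}m(Q)$, where $C_2\ge C_1$. Also, $\phi^2\ge e^{-C_1L}m(Q)$ almost everywhere on $Q\setminus F$. Starting from $Q_0$ and repeating the selection in each selected cube, we obtain
\[
\big|\{z\in Q_0:\ \phi^2(z)<e^{-jC_2L}m(Q_0)\}\big|\le(1-cL^{-n})^j,\qquad j\ge1 .
\]
The negative part of $\log(\phi^2/m(Q_0))$ therefore has norm at most $CL^{n+1}$ in $L^{2n}(Q_0)$. By \eqref{doubling} and \eqref{loglip}, the same holds for the negative part of $\log\phi^2-2h$. Its positive part is bounded by \eqref{upper}.
\end{proof}

\begin{proposition}\label{Puniq}
Let $\omega$ be a regular direction of two bound states $u$ and $v$. If $h_u-h_v$ vanishes to infinite order at $\omega$, then $u=\pm v$.
\end{proposition}

\begin{proof}
After changing signs, $u$ and $v$ are positive on a cone about $\omega$. Suppose that $u\ne v$. Let $h=\max\{h_u,h_v\}$, which is homogeneous and satisfies \eqref{loglip}, and let $p=\nabla h_u(\omega)=\nabla h_v(\omega)$. For large $s=e^t$, put $\xi=s\omega$, so that $h_u(\xi)=h_v(\xi)=p\cdot\xi$. Define
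\[
Z(t,y)=W^u_\xi(y)-W^v_\xi(y)=e^{-h(\xi)}u_0(y)(\phi_u-\phi_v)(\xi+y).
\]
Then $\|Z(t)\|>0$ for every $t$. We call $\{|y|\le s^{1/4}\}$ the inner region and its complement the outer region. In the outer region, $\ell(\xi)+\ell(\xi+y)\le C\log|y|$.

\emph{Step 1. For every $m$, $\|Z(t)\|=O(e^{-mt})$.} By \eqref{eqPsi}, the Taylor series of $\Psi_u$ at $(0,\omega)$ is determined by that of $h_u$ at $\omega$. Hence $\Psi_u-\Psi_v$ vanishes to infinite order at $(0,\omega)$. Since
\begin{equation}\label{scale}
\psi_u(\xi+y)=s\,\Psi_u(s^{-1},\omega+s^{-1}y),
\end{equation}
and likewise for $v$, we have $W^u_\xi/W^v_\xi=1+O(s^{-m})$ in the inner region, for every $m$. In the outer region, \eqref{upper} gives $|Z|\le Ce^{-|y|^2/4}$. This proves the claim.

\emph{Step 2. The equation for $Z$.} Let $c(a,b)=(f(a)-f(b))/(a-b)$, with $c(a,a)=f'(a)$. This function is continuous on $\R^2\setminus\{0\}$ and satisfies $c(\lambda a,\lambda b)=c(a,b)+\log\lambda^2$. Hence
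\begin{equation}\label{cab}
\big|c(a,b)-\max\{\log a^2,\log b^2\}\big|\le C .
\end{equation}
Fix an even mollifier $\varrho$ supported in the unit ball, and put
\[
H(t,y)=h(\xi+y)-h(\xi),\qquad V_0=2H*\varrho,\qquad
V_1=c(\phi_u,\phi_v)(\xi+y)-2h(\xi)-V_0-2+|p|^2 .
\]
By Proposition \ref{Plog}, $V_1$ is defined almost everywhere. Subtracting the equations \eqref{heat} for $W^u$ and $W^v$ gives
\begin{equation}\label{eqZ}
2Z_t=\Delta Z-|y|^2Z+V_0Z+V_1Z+(n+2-|p|^2)Z .
\end{equation}
With $\mathcal E=\int\big(|\nabla Z|^2+(1+|y|^2)Z^2\big)dy$, we claim that
\begin{equation}\label{V}
|V_0|\le\tfrac12|y|^2+C,\qquad|\partial_tV_0|\le Cs^{-1/8}(1+|y|^2),\qquad\|V_1Z\|^2\le Cs^{-1/8}\mathcal E .
\end{equation}

Let $H_1=H-p\cdot y$. By homogeneity, $\partial_tH=H-y\cdot\nabla H=H_1-y\cdot\nabla H_1$ in the sense of distributions. Therefore
\[
|V_0-2p\cdot y|\le2\sup_{B_1(y)}|H_1|,\qquad
|\partial_tV_0|\le C\sup_{B_1(y)}|H_1|+C(1+|y|)\operatorname*{osc}_{B_1(y)}H_1 .
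\]
In the inner region, Taylor's formula for $h_u$ and $h_v$ gives $\sup_{B_1(y)}|H_1|\le Cs^{-1/2}$. In the outer region, \eqref{loglip} bounds the supremum by $C|y|\log|y|$ and the oscillation by $C\log|y|$. This proves the first two inequalities in \eqref{V}.

In the inner region, \eqref{scale}, \eqref{eqPsi} and Taylor's formula show that $\psi_u(\xi+y)$ and $\psi_v(\xi+y)$ both equal $p\cdot(\xi+y)-\frac12|p|^2+O(s^{-1/2})$. Since $f'(a)=\log a^2+2$, the mean value theorem gives $V_1=O(s^{-1/2})$ there. Next, let $Q$ be a cube of the unit lattice that meets the outer region, with center $y_Q$. By \eqref{cab}, \eqref{loglip} and Proposition \ref{Plog}, applied to both $u$ and $v$,
\[
\|V_1\|_{L^{2n}(Q)}\le C(\log|y_Q|)^{2n+2}\le C|y_Q|^{1/4}.
\]
H\"older's inequality and \eqref{GN} then yield
\[
\int_QV_1^2Z^2\le C|y_Q|^{1/2}\|Z\|_{L^2(Q)}\|Z\|_{H^1(Q)}\le C|y_Q|^{-1/2}\int_Q\big(|\nabla Z|^2+|y|^2Z^2\big).
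\]
Summing over these cubes completes the proof of \eqref{V}.

\emph{Step 3. The Dirichlet quotient.} Let $A(t)=-\Delta+|y|^2-V_0+C_1$, with $C_1$ so large that $\langle AZ,Z\rangle\ge\frac12\mathcal E$. Then \eqref{eqZ} reads $2Z_t=-AZ+V_1Z+C_2Z$ for a constant $C_2$. Put $\cN=\langle AZ,Z\rangle/\|Z\|^2$. Since $(A-\cN)Z$ is orthogonal to $Z$, \eqref{V} gives
\begin{align*}
\|Z\|^2\frac{d\cN}{dt}&=-\langle(\partial_tV_0)Z,Z\rangle-\|(A-\cN)Z\|^2+\langle(A-\cN)Z,V_1Z\rangle\\
&\le-\langle(\partial_tV_0)Z,Z\rangle+\tfrac14\|V_1Z\|^2\le Ce^{-t/8}\cN\|Z\|^2 .
\end{align*}
Thus $\cN$ is bounded as $t\to\infty$. Using \eqref{V} once more,
\[
\frac d{dt}\log\|Z\|^2=-\cN+\frac{\langle V_1Z,Z\rangle}{\|Z\|^2}+C_2\ge-C .
\]
This contradicts Step 1.
\end{proof}

\subsection{The analysis of radial bound states}

Let $u$ be a radial bound state. Then $h_u(x)=\rho|x|$ for a number $\rho=\rho(u)$. The set $\Sigma_u$ is invariant under rotations, so it is empty by Proposition \ref{Pdim}. From \eqref{eqPsi} we compute
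\[
\Psi(\tau,X)=\rho|X|-\frac{\rho^2}2\tau-\frac{(n-1)\rho}{4|X|}\tau^2+O(\tau^3),
\]
and this expansion may be differentiated in $X$. Hence $u$ satisfies \eqref{radexp} with $\rho(u)$ in place of $\rho_k$.

The energy $u'^2+u^2(\log u^2-1)$ has derivative $-2(n-1)u'^2/r$ and tends to zero. It is therefore positive on $[0,\infty)$. Thus $u(0)\ne0$, and the zeros of $u$ are simple and finite in number.

We also need the Pohozaev function
\[
P=r^n\big(u'^2+u^2(\log u^2-1)\big)+(n-2)r^{n-1}uu',\qquad P'=r^{n-1}u^2(2\log u^2-n).
\]
It is known that $P\ge0$ (see \cite{Tang,LSZ}), and the proof is short. Since $P$ vanishes at $0$ and at infinity, it would otherwise have a negative minimum. At that point $u\ne0$, so $P'=0$ gives $\log u^2=n/2\ge1$, and $P''\ge0$ gives $uu'\ge0$. But then $P\ge0$ there.

\begin{lemma}\label{Ltrans}
Let $u,v$ be radial bound states and $R\ge0$. If $u'v=uv'$ at $R$, and $u$ and $v$ have the same number of zeros in $(R,\infty)$, then $u^2=v^2$ on $(R,\infty)$.
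\end{lemma}

\begin{proof}
Let $J_i$ and $\tilde J_i$ be the successive nodal intervals of $u$ and $v$ in $(R,\infty)$. Put
\[
m_i=\int_{J_i}r^{n-1}u^2dr,\qquad\tilde m_i=\int_{\tilde J_i}r^{n-1}v^2dr,\qquad c_i=\tilde m_i/m_i .
\]
By symmetry we may assume that $\sum\tilde m_i\le\sum m_i$. Let $T$ be the increasing homeomorphism of $[R,\infty)$ that maps $J_i$ onto $\tilde J_i$ and satisfies
\begin{equation}\label{transport}
T^{n-1}v^2(T)\,T'=c_i\,r^{n-1}u^2\quad\text{on }J_i .
\end{equation}
With $\nu=(n-2)/2\ge0$, define on $J_i$
\[
p=r^{n-2}u^2,\qquad\Omega=\frac{ru'}u+\nu,\qquad L=\log u^2,\qquad b=\frac{r^2}{T^2},\qquad\zeta=\frac r{TT'} .
\]
Let $\tilde p,\tilde\Omega,\tilde L$ be the corresponding quantities for $v$, evaluated at $T(r)$. Then
\[
\tilde p=c_ip\zeta,\qquad\tilde L=L+\log c_i+\log\zeta+\nu\log b,\qquad P=p\big(\Omega^2-\nu^2+r^2(L-1)\big),
\]
where $P$ is the Pohozaev function of $u$. Denoting $r\,d/dr$ by a dot, we have
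\begin{gather*}
\dot\Omega=\nu^2-\Omega^2-r^2L,\qquad \zeta\dot{\tilde\Omega}=b(\nu^2-\tilde\Omega^2)-r^2\tilde L,\qquad (p\zeta)^{\textstyle\cdot}=2pb\tilde\Omega,\\
\dot b=2b(1-b/\zeta),\qquad\dot P=r^2p(2L-n).
\end{gather*}
These relations give
\begin{align*}
\big(p\zeta(\tilde\Omega-\Omega)\big)^{\textstyle\cdot}&=pb(\tilde\Omega-\Omega)^2+(\zeta-b)P+r^2p\big(b(L-1)-\tilde L+\zeta\big),\\
\big(\tfrac12(1-b)P\big)^{\textstyle\cdot}&=(b^2/\zeta-b)P+r^2p(1-b)\big(L-\tfrac n2\big).
\end{align*}
Hence $\cR=p\zeta(\tilde\Omega-\Omega)+\frac12(1-b)P$ satisfies
\begin{equation}\label{identity}
\dot\cR=pb(\tilde\Omega-\Omega)^2+\frac{(\zeta-b)^2}\zeta P
+r^2p\big[(\zeta-1-\log\zeta)+\nu(b-1-\log b)-\log c_i\big].
\end{equation}

We next examine the endpoints of the intervals $J_i$. Near a zero $z\ge R$ of $u$, \eqref{transport} shows that $|T(r)-T(z)|$ is comparable to $|r-z|$. Thus $p\zeta(\tilde\Omega-\Omega)=O(|r-z|)$, and $\cR$ extends continuously to $z$. If $R>0$, then $b(R)=1$, and either both $u$ and $v$ vanish at $R$ or $\tilde\Omega(R)=\Omega(R)$. If $R=0$, then $b$ and $p\zeta$ are bounded near $0$, while $\tilde\Omega-\Omega$ and $P$ tend to zero. In all cases $\cR(R^+)=0$. At infinity, \eqref{radexp} and \eqref{transport} give $T/r\to1$, and so $\cR\to0$.

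Integrating \eqref{identity} against $dr/r$ and using $P\ge0$, we obtain
\[
0\le\int_R^\infty r^{n-1}u^2(\zeta-1-\log\zeta)\,dr\le\sum m_i\log c_i\le\sum m_i(c_i-1)\le0 .
\]
Therefore $\zeta\equiv1$ and every $c_i=1$. Since $T(R)=R$, we get $T(r)=r$, and \eqref{transport} gives $u^2=v^2$.
\end{proof}

\begin{proposition}\label{Porder}
If $u,v$ are radial bound states with $\rho(u)<\rho(v)$, then $u$ has fewer zeros than $v$.
\end{proposition}

\begin{proof}
Let $\vartheta_u$ be the continuous function on $[0,\infty)$ with $\cot\vartheta_u=-u'/u$ and $\vartheta_u\to0$ at infinity. At each zero of $u$ we have $\vartheta_u'=-1$. Hence $u$ has exactly $j$ zeros in $(R,\infty)$ if and only if $j\pi<\vartheta_u(R)\le(j+1)\pi$. In particular, $\vartheta_u(0)=(k+\frac12)\pi$, where $k$ is the number of zeros of $u$.

By \eqref{radexp}, $\vartheta_u<\vartheta_v$ for large $r$. If $\vartheta_u(R)=\vartheta_v(R)$ for some $R\ge0$, then Lemma \ref{Ltrans} gives $\rho(u)=\rho(v)$, which is excluded. Thus $\vartheta_u(0)<\vartheta_v(0)$.
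\end{proof}

\subsection{Proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}}

\begin{proof}[\bf Proof of Theorem \ref{T3}]
Part (i) follows from Lemma \ref{Lh} and \eqref{upper}, and part (iii) is Proposition \ref{Puniq}. At a regular direction, \eqref{eqPsi} gives
\[
\psi(r\omega)=r\Psi(r^{-1},\omega)=rh_u(\omega)-\tfrac12|\nabla h_u(\omega)|^2+O(r^{-1}).
\]
Since $h_u(\omega)=\omega\cdot\nabla h_u(\omega)$, this and Proposition \ref{Pdim} prove (ii).
\end{proof}

We use the following standard fact. If $F$ is smooth on an open subset of $\Sph$, then its zeros of finite order form a set of dimension at most $n-2$. Indeed, in local coordinates each of them lies on one of the countably many hypersurfaces $\{\partial^\alpha F=0,\ \nabla\partial^\alpha F\ne0\}$.

\begin{proof}[\bf Proof of Theorem \ref{T1}]
By Theorem \ref{T3}(ii), the set $E\setminus(\Sigma_u\cup\Sigma_v)$ has dimension greater than $n-2$, and $h_u=h_v$ on it. Hence $h_u-h_v$ vanishes to infinite order at one of its points, and Theorem \ref{T3}(iii) applies.
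\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
(i) A radial bound state $u_k$ with $k$ zeros exists by \cite{Shuai} for $k\ge1$, and $u_0$ is the Gausson. By Proposition \ref{Porder}, two radial bound states with the same number of zeros have the same indicator. They agree up to sign by Proposition \ref{Puniq}. The same two propositions show that $\rho_k=\rho(u_k)$ is strictly increasing. Clearly $\rho_0=0$, and \eqref{radexp} was proved above.

Suppose that the numbers $\rho_k$ are bounded, and let $\mu_k=u_k^2/\|u_k\|^2$. By \eqref{nehari} we have $D(0)=2G(0)$, so \eqref{Gh} gives $G(x)-G(0)\le h(x)$. In view of \eqref{laplace}, this means that $\int e^{2x\cdot z}\mu_k\,dz\le e^{|x|^2+2\rho_k|x|}$ for all $x$. Hence $\int|z|\mu_k\,dz$ is bounded in $k$. Integrating $P'$ over $(0,\infty)$ and using Jensen's inequality, we get
\[
\log\|u_k\|^2=\frac n2-\int\mu_k\log\mu_k\,dz\le\frac n2+\int|z|\mu_k\,dz+\log\int e^{-|z|}dz ,
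\]
so $\|u_k\|$ is bounded. On the other hand, \eqref{nehari} remains true for the restriction of $u_k$ to each nodal domain, so \eqref{LSI} gives $\|u_k\|^2\ge(k+1)\|u_0\|^2$. This contradiction shows that $\rho_k\to\infty$.

(ii) By Theorem \ref{T3}(ii), $h_u(\omega)=\rho+a\cdot\omega$ on $E\setminus\Sigma_u$. By \eqref{defh}, the indicator of $u(\cdot+a)$ is $h_u(x)-a\cdot x$. After this translation, $h_u=\rho$ on a subset of $\Sph$ of dimension greater than $n-2$. Hence the set $E'$ of regular directions at which $h_u(x)-\rho|x|$ vanishes to infinite order also has dimension greater than $n-2$.

Fix $\omega\in E'$. If $O\in O(n)$ and $O\omega\in E'$, then $\omega$ is a regular direction of $u\circ O$, whose indicator is $h_u\circ O$. Proposition \ref{Puniq} gives $u\circ O=\pm u$. Thus the orbit of $\omega$ under the compact group $\{O\in O(n):|u|\circ O=|u|\}$ contains $E'$. This orbit is a compact submanifold of $\Sph$ of dimension greater than $n-2$, so it is the whole sphere. Hence $|u|$ is radial, and so is $u$, because spheres are connected. By (i), $u=\pm u_k$ and $\rho=\rho_k$ for some $k$.
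\end{proof}

\end{document}
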